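\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ac}{\mathring{\mathcal{A}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\ww}{\mathbf{w}}
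\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[De Finetti theorems and the Yang--Baxter equation]{De Finetti type theorems without commutativity or freeness: orthogonal symmetry and the Yang--Baxter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman's theorem describes the orthogonally invariant sequences of commuting random variables, and its free analogue describes the sequences invariant under the quantum orthogonal groups. We describe all orthogonally invariant and all unitarily invariant sequences of $*$-random variables in a $W^*$-probability space, assuming neither commutativity nor any quantum symmetry. They are exactly the sequences of field operators on the Yang--Baxter deformed Fock spaces of Bo\.zejko and Speicher, formed over a von Neumann algebra of constants. The Yang--Baxter equation is a consequence of the symmetry: every exchangeable sequence carries a canonical solution, defined by a mixed moment of order four, and this solution determines the central limit of the sequence. In the tracial case we characterize the models that occur, and we show that the algebra of constants cannot in general be replaced by the tail algebra.
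\end{abstract}
\maketitle

\section{Introduction}

A group of $n\times n$ matrices acts on $n$ random variables by the substitutions
$$x_i\longmapsto \sum_{j=1}^n g_{j,i}\,x_j .$$
An infinite sequence is exchangeable if its distribution is unchanged by all the permutation groups $S_n$, and orthogonally invariant, or rotatable, if it is unchanged by all the orthogonal groups $O_n$. For commuting variables both classes are known. De Finetti's theorem says that the first consists of the conditionally independent, identically distributed sequences. Freedman's theorem \cite{Fr} says that the second consists of the conditionally Gaussian ones.

For noncommuting variables, K\"ostler \cite{Ko} proved that exchangeability still implies a form of conditional independence, but this form does not determine mixed moments such as $\phi(x_1x_2x_1x_2)$. The usual remedy is to enlarge the symmetry. Invariance under quantum permutations characterizes freeness with amalgamation \cite{KS}, and invariance under the quantum orthogonal groups characterizes operator-valued semicircular families \cite{Cu}; see also \cite{BCS}. Liu \cite{Liu} has classified the resulting de Finetti type theorems for $*$-random variables. His classification assumes either that the variables commute or that they are quantum exchangeable. He points out that without such a hypothesis even orthogonal invariance characterizes no universal independence relation, as the $q$-Gaussian variables of \cite{BS91} show.

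There are many other orthogonally invariant sequences: Clifford generators, independent GUE matrices of a fixed size, and the generalized Brownian motions of Bo\.zejko and Speicher \cite{BS96}. The moments of such a sequence are sums over pairings, with one weight for each pairing, and these infinitely many weights are tied together by a positivity condition.

\begin{question}\label{q1}
What are the orthogonally invariant sequences, if the variables neither commute nor have quantum symmetry? Is there one construction that produces all of them?
\end{question}

The same weights appear in the central limit theorem for exchangeable sequences \cite{SvW,BS96}. The limit has been identified in individual cases, see for instance \cite{KN}.

\begin{question}\label{q2}
Which distributions are central limits of exchangeable sequences?
\end{question}

Both questions are answered by the Fock spaces introduced in \cite{BS94}, once constants are allowed as in \cite{KW}. Let $H$ be a Hilbert bimodule over a von Neumann algebra $\B$. A \emph{twist} is a selfadjoint bimodule map $T$ on $H\otimes_\B H$ with $\|T\|\le1$ which satisfies the Yang--Baxter equation
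$$(T\otimes1)(1\otimes T)(T\otimes1)=(1\otimes T)(T\otimes1)(1\otimes T).$$
A twist deforms the Fock space over $H\otimes\ell^2(\N)$. Two vectors $\xi,\xi'\in H$ then give operators $X_i(\xi,\xi')$, the sum of the creation operator of $\xi\otimes\varepsilon_i$ and the annihilation operator of $\xi'\otimes\varepsilon_i$. We call $(X_i(\xi,\xi'))_{i\in\N}$ a \emph{twisted Gaussian sequence}. For $\B=H=\C$, the values $T=1,-1,0,q$ give Gaussian, Clifford, semicircular and $q$-Gaussian variables.

Throughout, $\phi$ is a faithful normal state, not necessarily tracial. Random variables are bounded, except that unbounded ones with all moments are allowed when $\phi$ is a trace, so that classical Gaussians are included. The precise conventions are in Section 2.

Our first result attaches a twist to every exchangeable sequence. We index the sequence by $\Z$ and condition on its past.

\begin{Theorem}\label{thm1}
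Let $(x_i)_{i\in\Z}$ be an exchangeable sequence generating $(\M,\phi)$. Put
$$\B=W^*(x_i:i\le0),\qquad \A=W^*(\B,x_1),\qquad H=L^2(\A)\ominus L^2(\B).$$
Let $\E$ be the $\phi$-preserving conditional expectation onto $\B$, and let $a_i$ be the copy of $a\in\A$ at the index $i\ge1$. Then the following hold.
\begin{enumerate}
\item There is a unique twist $T$ on $H$ such that, for $a,a',c,c'\in\A\cap\ker\E$,
$$\la a\otimes a',\,T(c\otimes c')\ra=\phi\big((a_2a'_1)^*\,c_1c'_2\big).$$
If $\phi$ is a trace, then $T$ is crossing symmetric.
\item Every mixed moment of elements $a_i$ with $\E[a]=0$, in which each index occurs exactly twice, equals the corresponding moment of the twisted Gaussian variables $X_i(a\Omega,a^*\Omega)$.
\item Let $y_i=x_i-\E[x_i]$. As $N\to\infty$, the sums
$$N^{-1/2}\big(y_{(j-1)N+1}+\cdots+y_{jN}\big),\qquad j\in\N,$$
converge in $*$-moments, jointly with $\B$, to $(X_j(y_1\Omega,y_1^*\Omega))_{j\in\N}$.
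\end{enumerate}
\end{Theorem}

The main result is the following de Finetti type theorem. We write $O_n^b\subset O_n$ and $U_n^b\subset U_n$ for the bistochastic groups, which fix the vector $(1,\dots,1)$.

\begin{Theorem}\label{thm2}
Let $(x_i)_{i\in\N}$ be a sequence of $*$-random variables generating $(\M,\phi)$.
\begin{enumerate}
\item It is $O$-invariant if and only if it has the $*$-moments of a twisted Gaussian sequence $(X_i)$.
\item It is $O^b$-invariant if and only if it has the $*$-moments of $(b+X_i)$, where $(X_i)$ is twisted Gaussian over some $\B$ and $b\in\B$.
\item It is $U$-invariant if and only if it has the $*$-moments of a twisted circular sequence $(X_i)$.
\item It is $U^b$-invariant if and only if it has the $*$-moments of $(b+X_i)$, where $(X_i)$ is twisted circular over some $\B$ and $b\in\B$.
\end{enumerate}
In each case, after extending the sequence to $\Z$, one can use the triple $(\B,H,T)$ of Theorem \ref{thm1}, and the equality of moments holds jointly with $\B$.
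\end{Theorem}

In other words, given its past, the future of a rotatable sequence is twisted Gaussian. For commuting variables $T$ is the flip and we recover Freedman's conclusion. For quantum exchangeable variables $T=0$ and we recover the semicircular families of \cite{Cu}. In those two cases the past can be replaced by the tail algebra. The last result shows that this fails in general, and it identifies the data that give tracial states.

\begin{Theorem}\label{thm3}
\leavevmode
\begin{enumerate}
\item The following three sets of joint $*$-distributions coincide:
\begin{itemize}
\item those of $O$-invariant sequences in tracial $W^*$-probability spaces;
\item the central limits of exchangeable sequences in such spaces;
\item those of the sequences $(X_i(\xi,J\xi))$ given by crossing symmetric twists.
\end{itemize}
\item There is a selfadjoint $O$-invariant sequence in a tracial $W^*$-probability space whose tail algebra is $\C$, but which does not come from any crossing symmetric twist over $\B=\C$.
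\end{enumerate}
\end{Theorem}

Let us compare this with earlier work. Gu\c t\u a and Maassen \cite{GM} realized every positive definite function on pairings on a Fock-like space, built from a representation of each $S_n$ and a sequence of maps between them. Operator-valued functions on pairings are used to describe noncommutative Brownian motions in Avsec's thesis \cite{Av}. In these descriptions there is separate data for every $n$, whereas here one operator on two particles determines everything.

The twisted Fock spaces and the scalar criterion for traciality are due to Bo\.zejko and Speicher \cite{BS94}. The operator-valued construction is due to Kumar and Wirth \cite{KW}, and extends Shlyakhtenko's semicircular systems \cite{Sh}. Correa da Silva and Lechner \cite{CL} showed that, on a Fock space which is already assumed to be twisted, a separating vacuum forces the Yang--Baxter equation and crossing symmetry. What we add is that the twisted form is itself forced by the distributional symmetry. Conditioning on an infinite part of the index set is a classical device, used for example by Aldous \cite{Al}. For the $q$-Fock space, a compression closely related to our $T$ is estimated by Ding and Yang \cite[Lemma A.2]{DY}.

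The paper is arranged as follows. Section 2 fixes the definitions. In Section 3 we show that conditional expectations over the past respect the order of the factors in a product. In Section 4 we construct the twist and derive the Yang--Baxter equation. Sections 5 and 6 prove Theorems \ref{thm1} and \ref{thm2}. Section 7 treats crossing symmetry, Section 8 proves Theorem \ref{thm3}, and Section 9 discusses the scope of the results.

\section{Definitions and Notation}

\subsection{Random variables and distributional symmetries}
A $W^*$-probability space $(\M,\phi)$ is a von Neumann algebra with a faithful normal state. It acts on $L^2(\M)$ with cyclic vector $\Omega$, modular conjugation $J$ and modular group $(\sigma_t)$. Inner products are linear in the second variable. A \emph{random variable} is an element of $\M$ or, when $\phi$ is a trace, of $L(\M)=\bigcap_{p<\infty}L^p(\M)$.

\begin{definition}
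Let $G=(G_n)$ be one of $S$, $O$, $O^b$, $U$, $U^b$. A sequence $(x_i)$ generating $\M$ is \emph{$G$-invariant} if, for all distinct $i_1,\dots,i_n$ and all $g\in G_n$, there is a $\phi$-preserving automorphism of $\M$ which sends $x_{i_k}$ to $\sum_lg_{l,k}x_{i_l}$ and fixes the other $x_i$. An $S$-invariant sequence is called \emph{exchangeable}.
\end{definition}

\begin{remark}\label{determinacy}
For bounded variables this is equivalent to invariance of the $*$-moments, because $\phi$ is faithful. The same is true in the tracial case if $\|x_i\|_p\le C\sqrt p$. Indeed, the Taylor series of $e^{it\operatorname{Re}x_i}$ and $e^{it\operatorname{Im}x_i}$ then converge in every $L^p$, so the $*$-moments of the $x_i$ determine those of these unitaries.
\end{remark}

For an unbounded exchangeable sequence we always assume that the conditional expectations of $x_1^*x_1$ and $x_1x_1^*$ onto the tail algebra are bounded. This is only a normalization; see Remark \ref{rescale}.

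The definition does not depend on the enumeration of the indices. An invariant sequence indexed by $\N$ can therefore be re-enumerated by $\Z$, and its positive half then has the original distribution. This is what we mean by extending it to $\Z$.

\subsection{Partitions}
For a word $\ii=(i_1,\dots,i_m)$, the partition $\ker\ii$ of $\{1,\dots,m\}$ joins $r$ and $s$ when $i_r=i_s$. We put $\delta_\pi(\ii)=1$ if $\pi\le\ker\ii$, and $\delta_\pi(\ii)=0$ otherwise. The set of pairings is $P_2(m)$, and $\operatorname{cr}(\pi)$ is the number of crossings of $\pi\in P_2(m)$. If a function $f(\ii)$ depends only on $\ker\ii$, we write $f(\pi)$ for its value on words with kernel $\pi$.

We use the first fundamental theorem of invariant theory in the following form \cite{BaS,TW}. Fix $d_1,\dots,d_m\in\{1,*\}$. Suppose that $f:\N^m\to\C$ satisfies
$$\sum_{\ii\in[n]^m}f(\ii)\,g_{i_1,j_1}^{d_1}\cdots g_{i_m,j_m}^{d_m}=f(\jj)\qquad(n\in\N,\ \jj\in[n]^m,\ g\in G_n).$$
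Then $f$ is a linear combination of functions $\delta_\pi$. For $G=O$ the partitions $\pi$ are pairings, and for $G=O^b$ their blocks have size at most two. For $U$ and $U^b$ the same holds, and in addition every pair joins a $1$ to a $*$.

\begin{lemma}\label{wick}
Let $f$ be as above, with $G\in\{O,O^b,U,U^b\}$. Suppose that $f(\pi)=0$ whenever $\pi$ has a singleton; this is automatic for $O$ and $U$. Then
$$f=\sum_{\pi\in P_2(m)}f(\pi)\,\delta_\pi .$$
For $U$ and $U^b$, we have $f(\pi)=0$ unless every pair of $\pi$ joins a $1$ to a $*$.
\end{lemma}
\begin{proof}
By M\"obius inversion, the coefficient of $\delta_\pi$ is a combination of the values $f(\rho)$ with $\rho\le\pi$. So it vanishes if $\pi$ has a singleton. Only pairings remain, and evaluating at a word with kernel $\pi$ gives the coefficient of $\delta_\pi$.
\end{proof}

\subsection{Bimodules}
We recall the standard facts on relative tensor products; see \cite[Chapter IX]{Ta}. Let $(\B,\phi)$ be a $W^*$-probability space. A \emph{bimodule} is a Hilbert space $H$ with commuting normal left and right actions of $\B$. A vector $\xi\in H$ is \emph{bounded} if $\Omega b\mapsto\xi b$ extends to a bounded operator $L_\xi:L^2(\B)\to H$. For bounded vectors, $\la\xi,\eta\ra_\B=L_\xi^*L_\eta$ belongs to $\B$.

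For bimodules $H$ and $K$, the bimodule $H\otimes K=H\otimes_\B K$ is spanned by the vectors $\xi\otimes\zeta$ with $\xi$ bounded, and
$$\la\xi\otimes\zeta,\eta\otimes\zeta'\ra=\la\zeta,\la\xi,\eta\ra_\B\,\zeta'\ra .$$
The operator $\ell(\xi):\zeta\mapsto\xi\otimes\zeta$ has norm at most $\|L_\xi\|$. If $\xi$ runs over a dense set of bounded vectors, the ranges of the $\ell(\xi)$ are total. The product is associative, with unit $H^{\otimes0}=L^2(\B)$. Bimodule maps can be tensored, and $\ell(\xi)^*(1\otimes S)=S\ell(\xi)^*$ for every bimodule map $S$.

If $\E:\M\to\B$ is a $\phi$-preserving conditional expectation, then $L^2(\M)$ is a bimodule with $\zeta b=Jb^*J\zeta$. Every $a\Omega$ with $a\in\M$ is bounded, and $\la a\Omega,c\Omega\ra_\B=\E[a^*c]$. Inside tensors and in $\ell(\cdot)$ we write $a$ for $a\Omega$.

Suppose that $\phi$ is a trace on $\B$. An \emph{involution} of $H$ is an antiunitary $J$ with $J^2=1$ and $J(b\xi c)=c^*(J\xi)b^*$. We call $\xi$ \emph{bi-bounded} if $\xi$ and $J\xi$ are bounded. Such vectors are dense. The involution extends to $H^{\otimes n}$ by reversing the order of the factors. For bi-bounded $\eta$, the operator $r(\eta):\zeta\mapsto\zeta\otimes\eta$ is bounded and equals $J\ell(J\eta)J$.

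\subsection{Twisted Gaussian sequences}
For an operator $T$ on $H\otimes H$, let $T_k$ denote $T$ acting on the factors $k$ and $k+1$ of $H^{\otimes n}$.

\begin{definition}
A \emph{twist} on $H$ is a selfadjoint bimodule map $T$ on $H\otimes H$ with $\|T\|\le1$ and $T_1T_2T_1=T_2T_1T_2$. It is \emph{crossing symmetric} if $\phi$ is a trace on $\B$, the bimodule $H$ has an involution $J$, and the form
$$\omega(\xi_1,\xi_2,\xi_3,\xi_4)=\la J\xi_2\otimes J\xi_1,\,T(\xi_3\otimes\xi_4)\ra$$
on bi-bounded vectors is invariant under cyclic permutations.
\end{definition}

The form $\omega$ is continuous in each variable separately. So cyclic invariance need only be checked on a dense subspace of bi-bounded vectors.

For a twist $T$ and $\sigma\in S_n$, let $T_\sigma$ be the product of the $T_k$ along a reduced expression of $\sigma$. Put $P_0=1$ and
$$P_n=\sum_{\sigma\in S_n}T_\sigma=(1\otimes P_{n-1})R_n,\qquad R_n=1+T_1+T_1T_2+\cdots+T_1\cdots T_{n-1}.$$
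The positivity theorem of \cite{BS94} states that $P_n\ge0$ whenever the $T_k$ are selfadjoint contractions satisfying the braid relations of $S_n$. The \emph{twisted Fock space} $\F_T(H)$ is the separated completion of $\bigoplus_{n\ge0}H^{\otimes n}$ for the form $\bigoplus_n\la\cdot,P_n\cdot\ra$. Its vacuum is $\Omega\in L^2(\B)$.

Let $q=\|T\|$ and $[n]_q=1+q+\cdots+q^{n-1}$. We have
$$P_n^2=(1\otimes P_{n-1})R_nR_n^*(1\otimes P_{n-1})\le[n]_q^2\,(1\otimes P_{n-1})^2,$$
hence $P_n\le[n]_q(1\otimes P_{n-1})$. For the twisted norms this gives
\begin{equation}\label{norm}
\|\ell(\xi):H^{\otimes(n-1)}\to H^{\otimes n}\|\le[n]_q^{1/2}\,\|L_\xi\|\le\sqrt n\,\|L_\xi\|.
\end{equation}
The twisted adjoint of $\ell(\xi)$ is $\ell(\xi)^\dagger=\ell(\xi)^*R_n$ on $H^{\otimes n}$, and it is zero on $L^2(\B)$.

We apply this to $H\otimes\ell^2(\N)$, with basis $(\varepsilon_i)$ of $\ell^2(\N)$ and twist $\widehat T=T\otimes\mathrm{flip}$. Its $n$th tensor power is the direct sum of the spaces $H^{\otimes n}\otimes\varepsilon_\ww$ over the words $\ww$ of length $n$.

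\begin{definition}
For bounded $\xi,\xi'\in H$, the \emph{twisted Gaussian sequence} $X_k=X_k(\xi,\xi')$, $k\in\N$, is defined on the finite-particle vectors of $\F_{\widehat T}(H\otimes\ell^2(\N))$ by $X_k=\ell(\xi\otimes\varepsilon_k)+\ell(\xi'\otimes\varepsilon_k)^\dagger$. Explicitly,
\begin{equation}\label{field}
X_k(\zeta\otimes\varepsilon_\ww)=\ell(\xi)\zeta\otimes\varepsilon_{k\ww}+\sum_{\ww=\pp k\qq}\ell(\xi')^*T_1\cdots T_{|\pp|}\,\zeta\otimes\varepsilon_{\pp\qq}.
\end{equation}
We have $X_k(\xi,\xi')^*=X_k(\xi',\xi)$, and moments are taken in the vacuum.

The sequence is \emph{twisted circular} if the circle group has a representation $(\theta_z)$ on $H$ by unitary bimodule maps such that
$$\theta_z\xi=z\xi,\qquad\theta_z\xi'=\bar z\xi',\qquad T(\theta_z\otimes\theta_w)=(\theta_w\otimes\theta_z)T.$$
\end{definition}

\begin{remark}\label{rule}
Consider a vacuum moment in which every index occurs exactly twice. Expanding it by \eqref{field}, only one term survives: each index is created at its right occurrence and annihilated at its left occurrence. Indeed, an index cannot be annihilated before it is created, and an index created twice is never removed. The surviving term contains one factor $T_k$ for each crossing of the pairing.
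\end{remark}

\begin{lemma}\label{easy}
The joint $*$-moments of a twisted Gaussian sequence and $\B$ are invariant under $O_n$ for every $n$. For a twisted circular sequence they are invariant under $U_n$. The $*$-moments of $X_k$ of order $m$ are bounded by $C^m\sqrt{m!}$.
\end{lemma}
\begin{proof}
Let $V$ be a unitary bimodule map on $H\otimes\ell^2(\N)$ such that $V\otimes V$ commutes with $\widehat T$. Then $\bigoplus_nV^{\otimes n}$ is unitary on the Fock space, fixes $\Omega$, commutes with $\B$, and conjugates $\ell(\eta)$ to $\ell(V\eta)$. Taking $V=1\otimes g$ with $g\in O_n$ gives the first claim.

In the circular case, $V=\bigoplus_k\theta_{z_k}$ gives $X_k\mapsto z_kX_k$. The diagonal unitaries and $O_n$ generate $U_n$, so the second claim follows. The last claim follows from \eqref{norm}.
\end{proof}

\section{Conditional expectations for exchangeable sequences}

In Sections 3--5, $(x_i)_{i\in\Z}$ is an exchangeable sequence generating $\M$. By a \emph{polynomial} we mean an element of the $*$-algebra generated by the von Neumann algebras $W^*(x_i)$. Every injection $h:\Z\to\Z$ preserves the moments of polynomials. Since $\phi$ is faithful, $h$ induces a normal $\phi$-preserving endomorphism $\gamma_h$ of $\M$ with $\gamma_h(x_i)=x_{h(i)}$.

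For $F\subset\N$, put
$$\M_F=W^*(x_i:\ i\le0\text{ or }i\in F),$$
and let $e_F$ be the projection onto $L^2(\M_F)$. Thus $\B=\M_\emptyset$. We write $\A_i=\M_{\{i\}}$ and $\A=\A_1$. For $a\in\A$, let $a_i\in\A_i$ be its image under the transposition of $1$ and $i$.

For a word $\ii$ in $\N$, let $L_\ii$ be the closed span of $\A_{i_1}\cdots\A_{i_m}\Omega$, with $L_\emptyset=L^2(\B)$. Let $\ii|_F$ be the word obtained by deleting the letters outside $F$.

\begin{proposition}\label{expect}
For every $F\subset\N$ there is a $\phi$-preserving conditional expectation $\E_F:\M\to\M_F$. Moreover,
\begin{enumerate}
\item $\E_F\E_{F'}=\E_{F\cap F'}$;
\item $e_FL_\ii\subset L_{\ii|_F}$ for every word $\ii$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose injections $h_n$ of $\Z$ which fix $F\cup\{-n,\dots,0\}$ pointwise and send all other integers below $-n$. Let $V_n$ be the isometry $z\Omega\mapsto\gamma_{h_n}(z)\Omega$.

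For polynomials $z$ and $z'$, the number $\phi(z'\gamma_{h_n}(z))$ is constant for large $n$, by exchangeability. So $V_n$ converges weakly to a contraction $V$. The range of $V$ lies in $L^2(\M_F)$. Also $V$ is the identity on that space, since each polynomial in $\M_F$ is eventually fixed. Hence $V=e_F$.

For $z\in\M$, the bounded sequence $\gamma_{h_n}(z)$ therefore converges $\sigma$-weakly to an element $\E_F[z]\in\M_F$ with $\E_F[z]\Omega=e_Fz\Omega$. This is the required expectation.

We have $\gamma_{h_n}(\M_{F'})\subset\M_{F\cap F'}$, which gives (1). Finally, $\gamma_{h_n}(\A_i)$ lies in $\A_i$ for $i\in F$ and in $\B$ for $i\notin F$. Factors in $\B$ can be absorbed into their neighbours, so $V_nL_\ii\subset L_{\ii|_F}$. A closed subspace is weakly closed, and (2) follows.
\end{proof}

Property (2) is the reason for conditioning on the past. An index that is integrated out leaves only constants behind, and the other factors keep their order.

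By Takesaki's theorem \cite[Theorem IX.4.2]{Ta}, each $\M_F$ is invariant under $(\sigma_t)$ and $\E_F$ commutes with $\sigma_t$. We write
$$\E=\E_\emptyset,\qquad\Ac=\A\cap\ker\E,\qquad e^{(k)}=e_{\N\setminus\{k\}}.$$
The projections $e^{(k)}$ commute with each other. The projection $e^{(k)}$ commutes with $\A_j$ for $j\ne k$, and
\begin{equation}\label{compress}
e^{(k)}a_ke^{(k)}=\E[a]\,e^{(k)}\qquad(a\in\A).
\end{equation}
In particular, a mixed moment vanishes if some index occurs in exactly one factor and that factor is centered.

For $z\in W^*(x_1)$, the proof shows that $\E[z]$ is the weak limit of the copies of $z$ at indices tending to $-\infty$. So it is the expectation of $z$ onto the tail algebra. This extends to $L^1$ in the tracial case, and our normalization says that $\E[x_1^*x_1]$ and $\E[x_1x_1^*]$ are bounded.

\section{The Yang--Baxter operator of an exchangeable sequence}

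Let $H=L^2(\A)\ominus L^2(\B)$, which is the closure of $\Ac\Omega$. In this section all words have distinct letters in $\N$. For such a word $\ii$ of length $n$, let $K_\ii$ be the closed span of the vectors $a^1_{i_1}\cdots a^n_{i_n}\Omega$ with $a^1,\dots,a^n\in\Ac$, and put $K_\emptyset=L^2(\B)$. The reversed word is denoted by $\bar\ii$.

\begin{lemma}\label{W}
There are isometric bimodule maps $W_\ii:H^{\otimes n}\to L^2(\M)$ with range $K_\ii$, where $W_\emptyset$ is the inclusion, such that the following hold.
\begin{enumerate}
\item $a_kW_\ii=W_{k\ii}\,\ell(a)$ for $a\in\Ac$ and $k\notin\ii$.
\item $e^{(j)}W_\ii=W_\ii$ if $j\notin\ii$, and $e^{(j)}W_\ii=0$ if $j\in\ii$.
\item $JK_\ii=K_{\bar\ii}$.
\item $W_{\pp'\qq}^*W_{\pp\qq}=(W_{\pp'}^*W_\pp)\otimes1$ if $\pp'$ is a rearrangement of $\pp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define the maps recursively by (1). The range of $W_\ii$ is fixed by $e^{(k)}$, so \eqref{compress} gives
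$$\la a_kW_\ii\zeta,\,c_kW_\ii\zeta'\ra=\la\zeta,\E[a^*c]\zeta'\ra .$$
Hence $W_{k\ii}$ is a well-defined isometry. It is a bimodule map because $\Ac$ is a left $\B$-module and $a_k$ commutes with the right action. Statement (2) also follows from \eqref{compress}.

The space of centered elements of $\A_j$ is invariant under the adjoint and under $(\sigma_t)$. Thus $K_\ii$ is spanned by vectors $z\Omega$ in which every factor of $z$ is entire analytic. For these, $Jz\Omega=\sigma_{-i/2}(z^*)\Omega\in K_{\bar\ii}$. This proves (3).

For (4), take elementary tensors $\eta,\eta'$ of elements of $\Ac$, and let $z,z'$ be the corresponding products along $\pp,\pp'$. By Proposition \ref{expect}(1),
$$\la z'W_\qq\zeta',\,zW_\qq\zeta\ra=\la\zeta',\E[z'^*z]\zeta\ra .$$
Since $\E[z'^*z]=\la W_{\pp'}\eta',W_\pp\eta\ra_\B=\la\eta',W_{\pp'}^*W_\pp\eta\ra_\B$, the claim follows.
\end{proof}

If $\jj$ is a rearrangement of $\ii$, put $[\jj|\ii]=W_\jj^*W_\ii$. This is a contractive bimodule map. By exchangeability it does not change when the letters are renamed.

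\begin{definition}
The \emph{twist of the sequence} is $T=[21|12]$.
\end{definition}

Renaming gives $T^*=[12|21]=T$. The next lemma is the main step.

\begin{lemma}\label{contract}
For $a\in\Ac$, the operator $e^{(k)}a_k^*$ maps $K_{\pp k\qq}$ into $K_{\pp\qq}$. Consequently,
\begin{equation}\label{A}
e^{(k)}a_k^*\,W_{\pp k\qq}=W_{\pp\qq}\,\ell(a)^*\,[k\pp\qq|\pp k\qq],
\end{equation}
and for every rearrangement $\rr$ of $\pp\qq$,
\begin{equation}\label{B}
[k\rr|\pp k\qq]=\big(1\otimes[\rr|\pp\qq]\big)\,[k\pp\qq|\pp k\qq].
\end{equation}
\end{lemma}
\begin{proof}
Let $v\in K_{\pp k\qq}$ and $v'=e^{(k)}a_k^*v$. Proposition \ref{expect}(2), applied to the word $k\pp k\qq$, gives $v'\in L_{\pp\qq}$.

Split each factor into its expectation and its centered part. This shows that $L_{\pp\qq}$ is the sum of the spaces $K_\ww$ over the subwords $\ww$ of $\pp\qq$. The sum is orthogonal by Lemma \ref{W}(2). For $j\in\pp\qq$ we have $e^{(j)}v'=e^{(k)}a_k^*e^{(j)}v=0$. So $v'$ has no component on a proper subword, that is, $v'\in K_{\pp\qq}$.

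It follows that $v'=W_{\pp\qq}W_{\pp\qq}^*a_k^*v$. By Lemma \ref{W}(1), $W_{\pp\qq}^*a_k^*=\ell(a)^*W_{k\pp\qq}^*$, which gives \eqref{A}.

Now multiply \eqref{A} on the left by $W_\rr^*$. Since $W_\rr^*e^{(k)}a_k^*=\ell(a)^*W_{k\rr}^*$, we obtain
$$\ell(a)^*[k\rr|\pp k\qq]=[\rr|\pp\qq]\,\ell(a)^*[k\pp\qq|\pp k\qq]=\ell(a)^*\big(1\otimes[\rr|\pp\qq]\big)[k\pp\qq|\pp k\qq].$$
The ranges of the $\ell(a)$ are total, so \eqref{B} holds.
\end{proof}

\begin{proposition}\label{string}
We have $[k\pp\qq|\pp k\qq]=T_1T_2\cdots T_{|\pp|}$.
\end{proposition}
\begin{proof}
By Lemma \ref{W}(4) we may assume that $\qq$ is empty. Put $C_m=[k\pp|\pp k]$, where $m=|\pp|$, so that $C_0=1$.

Write $\pp=j\pp'$. Apply \eqref{B} with $j$ as the distinguished letter, and then Lemma \ref{W}(4):
$$C_m^*=[j\pp'k|kj\pp']=\big(1\otimes[\pp'k|k\pp']\big)[jk\pp'|kj\pp']=(1\otimes C_{m-1}^*)\,T_1 .$$
Thus $C_m=T_1(1\otimes C_{m-1})$, and the claim follows by induction.
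\end{proof}

\begin{proposition}\label{YB}
The operator $T$ satisfies $T_1T_2T_1=T_2T_1T_2$.
\end{proposition}
\begin{proof}
We compute $[321|123]$ in two ways. By \eqref{B} and Proposition \ref{string},
$$[321|123]=T_2\,[312|123]=T_2T_1T_2 .$$
Formula \eqref{B} with $\pp$ empty gives $[321|312]=T_2$. Hence $[321|123]=[321|312]\,[312|123]$. In terms of the projections $Q_\ii=W_\ii W_\ii^*$, this reads
$$Q_{321}Q_{123}=Q_{321}Q_{312}Q_{123}.$$
By Lemma \ref{W}(3), $JQ_\ii J=Q_{\bar\ii}$. Conjugating by $J$ and then taking adjoints, we get
$$Q_{321}Q_{123}=Q_{321}Q_{213}Q_{123}.$$
Therefore $[321|123]=[321|213]\,[213|123]$. By Proposition \ref{string} the first factor is $T_1T_2$ and the second is $T_1$.
\end{proof}

\section{Proof of Theorem 1}

We call $y$ \emph{admissible} if $y\in\Ac$, or if $\phi$ is a trace, $y\in L(\A)$, $\E[y]=0$, and $\E[y^*y]$ and $\E[yy^*]$ are bounded. For admissible $y$, the vectors $y\Omega,y^*\Omega\in H$ are bounded. Put $X_i[y]=X_i(y\Omega,y^*\Omega)$, formed with the twist of Section 4.

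\begin{proposition}\label{pairs}
Let $y^1,\dots,y^m$ be admissible, let $b_0,\dots,b_m\in\B$, and let $\ker\ii$ be a pairing. Then
$$\phi\big(b_0y^1_{i_1}b_1\cdots y^m_{i_m}b_m\big)=\big\la\Omega,\ b_0X_{i_1}[y^1]\,b_1\cdots X_{i_m}[y^m]\,b_m\Omega\big\ra .$$
\end{proposition}
\begin{proof}
Suppose first that the $y^r$ are bounded. For each index $k$, insert $e^{(k)}$ immediately to the left of the left occurrence of $k$. This does not change the moment, because $e^{(k)}$ commutes with everything further to the left and fixes $\Omega$.

Apply the factors to $\Omega$ from right to left. At every stage the vector has the form $W_\ww\zeta$, where $\ww$ lists the indices seen exactly once so far. Indeed, $bW_\ww\zeta=W_\ww b\zeta$ for $b\in\B$. At the right occurrence of $k$, Lemma \ref{W}(1) gives
$$y_kW_\ww\zeta=W_{k\ww}\,\ell(y)\zeta .$$
At the left occurrence we have $\ww=\pp k\qq$, and \eqref{A} with Proposition \ref{string} gives
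$$e^{(k)}y_kW_\ww\zeta=W_{\pp\qq}\,\ell(y^*)^*\,T_1\cdots T_{|\pp|}\zeta .$$
These are the two terms of \eqref{field}, used exactly as in Remark \ref{rule}. So the moments agree.

Now let $\phi$ be a trace and let $y$ be admissible. Put $p_R=1_{[0,R]}(|y|)$ and $a^R=yp_R-\E[yp_R]\in\Ac$. Then $a^R\to y$ in every $L^p$, and
$$\E[a^{R*}a^R]\le\E[y^*y],\qquad\E[a^Ra^{R*}]\le\E[yy^*].$$
By H\"older's inequality, the left side of the asserted formula passes to the limit.

For the right side, let $\eta_R$ be $(a^R-y)\Omega$ or $(a^R-y)^*\Omega$. Then $\|\eta_R\|\to0$, and the norms $\|L_{\eta_R}\|$ are bounded. For a bounded vector $\mu$, the elements $\la\eta_R,\eta_R\ra_\B$ and $\la\eta_R,\mu\ra_\B$ are bounded in norm and tend to zero in $L^1(\B)$ and $L^2(\B)$ respectively. So they tend to zero strongly. Hence $\ell(\eta_R)$ and $\ell(\eta_R)^*$ tend to zero strongly and boundedly, and the right side passes to the limit too.
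\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(1) The stated formula is the definition $T=W_{21}^*W_{12}$, and $T$ is a twist by Proposition \ref{YB}. If $\phi$ is a trace, the modular conjugation restricts to an involution of $H$. For $a^1,\dots,a^4\in\Ac$,
$$\omega(a^1\Omega,a^2\Omega,a^3\Omega,a^4\Omega)=\phi(a^1_1a^2_2a^3_1a^4_2).$$
This is cyclically invariant, by the trace property and exchangeability.

(2) This is Proposition \ref{pairs}.(3) Fix $d_r\in\{1,*\}$ and $b_r\in\B$, and put $f(\ii)=\phi(b_0y^{d_1}_{i_1}b_1\cdots y^{d_m}_{i_m}b_m)$. The corresponding moment of the sums numbered $j_1,\dots,j_m$ is $N^{-m/2}\sum_\ii f(\ker\ii)$, where $i_r$ runs over the $j_r$th block of $N$ indices.

Kernels with a singleton contribute zero. Kernels with fewer than $m/2$ blocks contribute $O(N^{-1/2})$. A pairing $\pi$ is the kernel of $\delta_\pi(\jj)N^{m/2}(1+o(1))$ of these words. So the limit is $\sum_{\pi\in P_2(m)}f(\pi)\delta_\pi(\jj)$. By Lemmas \ref{easy} and \ref{wick} and Proposition \ref{pairs}, this is the twisted Gaussian moment.
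\end{proof}

The number $\|T\|$ is the cosine of the angle between $K_{12}$ and $K_{21}$, so it involves only two indices of the future. It nevertheless controls pair moments of every order.

\begin{corollary}
Let $q=\|T\|$, let $y$ be admissible, and put $\sigma^2=\max(\|\E[y^*y]\|,\|\E[yy^*]\|)$. If $\ker\ii=\pi$ is a pairing, then
$$\big|\phi(y_{i_1}^{d_1}\cdots y_{i_m}^{d_m})\big|\le q^{\operatorname{cr}(\pi)}\sigma^m .$$
If $q<1$, the central limit of $(y_i)$ is bounded, with norm at most $2\sigma/\sqrt{1-q}$.
\end{corollary}
\begin{proof}
The first claim follows from Proposition \ref{pairs} and Remark \ref{rule}. The second follows from \eqref{norm}.
\end{proof}

\section{Proof of Theorem 2}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $(x_i)$ has the $*$-moments of one of the four models. Bistochastic matrices fix constant sequences, so Lemma \ref{easy} shows that these moments are invariant under the corresponding group. The moment bound in that lemma and Remark \ref{determinacy} then give the invariance of $(x_i)$.

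Conversely, let $(x_i)$ be $G$-invariant, and extend it to $\Z$. It is exchangeable because $S_n\subset G_n$. Put $b=\E[x_1]$ and $y_i=x_i-b$ for $i\ge1$. Then $y=y_1$ is admissible. For $G=O$ or $U$, the automorphism $x_1\mapsto-x_1$ fixes $\B$, so $b=0$.

In all four cases, an element $g\in G_n$ acting on the indices $1,\dots,n$ fixes $\B$ and sends $y_i$ to $\sum_jg_{j,i}y_j$. Hence every function
$$f(\ii)=\phi\big(b_0y^{d_1}_{i_1}b_1\cdots y^{d_m}_{i_m}b_m\big),\qquad b_r\in\B,\quad d_r\in\{1,*\},$$
is $G$-invariant. It vanishes when $\ker\ii$ has a singleton, by \eqref{compress}. Lemma \ref{wick} gives
\begin{equation}\label{f}
f=\sum_{\pi\in P_2(m)}f(\pi)\,\delta_\pi .
\end{equation}
The corresponding moment function of $(X_i[y])$ has an expansion of the same form, by Lemmas \ref{easy} and \ref{wick}. Its coefficients are the same, by Proposition \ref{pairs}. Thus $(x_i)_{i\ge1}$ and $(b+X_i[y])_{i\ge1}$ have the same $*$-moments jointly with $\B$. This proves (1) and (2).

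For $G=U$ or $U^b$, it remains to show that $(X_i[y])$ is twisted circular. In \eqref{f}, only pairings that join each $1$ to a $*$ contribute. So multiplying one variable $y_k$ by a scalar $z$ of modulus one preserves all joint $*$-moments with $\B$. By the argument of Remark \ref{determinacy}, this substitution extends to a $\phi$-preserving automorphism $\theta_z^{(k)}$ of $\M$ which fixes $\B$ and the other $y_j$.

The automorphism $\theta^{(1)}_z$ preserves $\A$, and so induces a unitary bimodule map $\theta_z$ of $H$. We have $\theta_zy\Omega=zy\Omega$ and $\theta_zy^*\Omega=\bar zy^*\Omega$. If $\Theta$ is the unitary implementing $\theta_z^{(1)}\theta_w^{(2)}$, then
$$\Theta W_{12}=W_{12}(\theta_z\otimes\theta_w),\qquad\Theta W_{21}=W_{21}(\theta_w\otimes\theta_z).$$
Since $T=W_{21}^*W_{12}$, we get $T(\theta_z\otimes\theta_w)=(\theta_w\otimes\theta_z)T$, as required.
\end{proof}

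\begin{remark}\label{rescale}
Suppose that $\phi$ is a trace and drop the normalization of Section 2. Put $c=(1+\E[x_1^*x_1]+\E[x_1x_1^*])^{1/2}\in L(\B)$. Then $y=c^{-1}(x_1-\E[x_1])c^{-1}$ is admissible, and the proof applies to it unchanged. So every invariant sequence with finite moments has the form $x_i=b+c\,X_i\,c$ in distribution, with $b,c\in L(\B)$.
\end{remark}

\begin{remark}
If $\M$ is commutative, then $W_{12}(a\otimes c)=W_{21}(c\otimes a)$, so $T$ is the flip and the moments are those of conditionally Gaussian variables.

If the sequence is quantum exchangeable, it is free over its tail algebra \cite{KS,Cu2}. Then the $\A_i$ are free over $\B$, so $T=0$. For $T=0$, the twisted Gaussian variables are free $\B$-valued semicircular systems, and these are invariant under the quantum orthogonal groups \cite{Cu}. Hence an $O$-invariant sequence has quantum orthogonal symmetry exactly when its twist vanishes.
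\end{remark}

\section{Properties of crossing symmetric twists}

We now show that crossing symmetry makes the vacuum a trace. Versions of this statement appear in \cite{BS94,CL,KW}. We include a proof in the form needed here, which allows $\|T\|=1$. For bi-bounded $\xi$, put $X(\xi)=\ell(\xi)+\ell(J\xi)^\dagger$ on $\F_T(H)$.

\begin{proposition}\label{trace}
Let $T$ be a crossing symmetric twist. The operators $X(\xi)$ with $\xi=J\xi$ are essentially selfadjoint on the finite-particle vectors. Let $\NN$ be the von Neumann algebra generated by $\B$ and their unitary groups. Then the vacuum state is a faithful trace on $\NN$, and $X(\xi)\in L(\NN)$ for every bi-bounded $\xi$.
\end{proposition}
\begin{proof}
Invariance of $\omega$ under a rotation by two steps says that $JT=TJ$. Hence $JT_kJ=T_{n-k}$ on $H^{\otimes n}$, so $J$ commutes with $P_n$ and acts on $\F_T(H)$. Put $Y(\eta)=JX(J\eta)J$. On $H^{\otimes n}$,
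$$Y(\eta)=r(\eta)+r(J\eta)^*(1+T_{n-1}+T_{n-1}T_{n-2}+\cdots+T_{n-1}\cdots T_1).$$

We claim that $X(\xi)$ commutes with $Y(\eta)$. The left and right creation operators commute, and therefore so do their twisted adjoints. On $H^{\otimes n}$, the mixed terms of the commutator equal $\Phi_n-\Psi_n$, where
$$\Phi_n(\xi,\eta)=\ell(J\xi)^*T_1\cdots T_n\,r(\eta),\qquad\Psi_n(\xi,\eta)=r(J\eta)^*T_n\cdots T_1\,\ell(\xi).$$
We prove $\Phi_n=\Psi_n$ by induction. For $n=0$, it is the identity $\la(J\xi)c,b\eta\ra=\la cJ\eta,\xi b\ra$ for $b,c\in\B$, which holds because $J$ is an involution.

For $n\ge1$, take bi-bounded $\zeta,\zeta'$, and define the bounded vectors
$$\xi'=\ell(\zeta)^*T(J\xi\otimes\zeta'),\qquad\xi''=\ell(\zeta')^*T(\xi\otimes\zeta).$$
For bi-bounded $\mu$, crossing symmetry gives
$$\la J\mu,\xi''\ra=\omega(\mu,J\zeta',\xi,\zeta)=\omega(J\zeta',\xi,\zeta,\mu)=\la\xi',\mu\ra=\la J\mu,J\xi'\ra .$$
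So $\xi''=J\xi'$, and this vector is bi-bounded. Moving $\ell(\zeta)$ and $\ell(\zeta')^*$ past the operators $T_2,\dots,T_n$, we find
$$\ell(\zeta')^*\Phi_n(\xi,\eta)\ell(\zeta)=\Phi_{n-1}(J\xi',\eta),\qquad\ell(\zeta')^*\Psi_n(\xi,\eta)\ell(\zeta)=\Psi_{n-1}(\xi'',\eta).$$
These are equal by the induction hypothesis, which proves the claim.

By \eqref{norm}, the finite-particle vectors are entire analytic for $X(\xi)$ and $Y(\eta)$, and the double exponential series converge on them. For $\xi=J\xi$ and $\eta=J\eta$, these operators are therefore essentially selfadjoint and their unitary groups commute. Also, $X(\xi)$ commutes with the right action of $\B$, and $Y(\eta)$ commutes with the left action.

We have $X(\xi)\Omega=Y(\xi)\Omega$, hence $e^{itX(\xi)}\Omega=e^{itY(\xi)}\Omega$, and also $b\Omega=\Omega b$. Thus each generator $u$ of $\NN$ has a partner $u'\in\NN'$ with $u\Omega=u'\Omega$ and $u^*\Omega=u'^*\Omega$. For $z\in\NN$,
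$$\la\Omega,zu\Omega\ra=\la u'^*\Omega,z\Omega\ra=\la\Omega,uz\Omega\ra .$$
So the vacuum state is a trace.

The closure of $\NN\Omega$ contains every polynomial in $\B$ and the $X(\xi)$ applied to $\Omega$. By induction on the number of factors, it contains all elementary tensors of bi-bounded vectors. Hence $\Omega$ is a cyclic trace vector, and so it is separating. For $\xi=J\xi$, all moments of $X(\xi)$ are finite by \eqref{norm}. The general case follows by linearity.
\end{proof}

If $T$ is crossing symmetric, so is $\widehat T$. Indeed, its form on the vectors $\xi_r\otimes\varepsilon_{i_r}$ is $\delta_{i_1,i_3}\delta_{i_2,i_4}\,\omega(\xi_1,\dots,\xi_4)$. Thus Proposition \ref{trace} applies to the sequences $X_i(\xi,J\xi)$.

\section{Proof of Theorem 3}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
An $O$-invariant sequence is exchangeable and centered, and is its own central limit. By Theorem \ref{thm1}, a central limit in a tracial space comes from a crossing symmetric twist, with $\xi=y\Omega$ and $\xi'=y^*\Omega=J\xi$.

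Finally, let $X_i=X_i(\xi,J\xi)$ come from a crossing symmetric twist. By Proposition \ref{trace}, the sequence lies in a tracial $W^*$-probability space. It is $O$-invariant by Lemma \ref{easy} and Remark \ref{determinacy}. It satisfies our normalization, since $X_i^*X_i$ and $X_iX_i^*$ converge weakly in $L^2$ to $\la\xi,\xi\ra_\B$ and $\la J\xi,J\xi\ra_\B$.
\end{proof}

For the second part we need a restriction on the scalar models. For $k\ge2$ and distinct indices $1,\dots,k,a_1,\dots,a_k$, let $\pi_k$ be the kernel of the word
$$(a_1,1,2,a_1,\ \ a_2,2,3,a_2,\ \ \dots,\ \ a_k,k,1,a_k).$$
It has $2k$ pairs, and its crossing graph is a cycle of length $2k$.

\begin{lemma}\label{cycle}
Let $T$ be a crossing symmetric twist over $\C$, let $\xi=J\xi$, and let $f(\pi)$ denote the moments of $(X_i(\xi,\xi))$. Then there is a positive Hilbert--Schmidt operator $D$ such that $f(\pi_k)=\operatorname{Tr}(D^k)$ for all $k\ge2$.
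\end{lemma}
\begin{proof}
Put $D=(\ell(\xi)^*T\ell(\xi))^2$, a positive operator on $H$, and $v=\ell(\xi)^*T_1T_2\,\xi^{\otimes3}\in H\otimes H$. Write $Z_{ij}=X_aX_iX_jX_a$, where the index $a$ is used nowhere else.

We evaluate moments by Remark \ref{rule}. If $i$ and $j$ are both created in $Z_{ij}$, then $Z_{ij}$ sends $\Omega$ to $v\otimes\varepsilon_{ij}$. If $j$ is annihilated and $i$ is created, it sends $\zeta\otimes\varepsilon_{j\ww}$ to $(D\otimes1)\zeta\otimes\varepsilon_{i\ww}$.

Write $X_i(\eta)=X_i(\eta,J\eta)$. Since the vacuum is a trace, for $\eta,\eta'\in H$ we get
$$\la\eta',D\eta\ra=\la\Omega,X_1(J\eta')Z_{12}X_2(\eta)\Omega\ra=\la\Omega,X_2(\eta)X_1(J\eta')Z_{12}\Omega\ra=\la\eta'\otimes J\eta,v\ra .$$
So $D$ is Hilbert--Schmidt with kernel $v$. Finally, $Z_{12}^*=Z_{21}$ and $D=D^*$, so
$$f(\pi_k)=\la\Omega,Z_{12}Z_{23}\cdots Z_{k1}\Omega\ra=\la v,(D^{k-2}\otimes1)v\ra=\operatorname{Tr}(D^k).\qedhere$$
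\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(2)]
Fix $0<s<1$ with $1/s\notin\N$. Let $(g_i)$ be independent standard Gaussian variables, and let $p$ be a projection of trace $s$ which is free from the algebra they generate. In the corner cut down by $p$, with its normalized trace, put
$$x_i=s^{-1/2}\,pg_ip .$$
This sequence is selfadjoint and $O$-invariant.

Its tail algebra is fixed by all finite permutations. The $L^2$-space of the free product is the sum of $L^2(W^*(p))$ and of tensor products containing a centered Gaussian factor. On the latter, permutations sending every index to infinity tend weakly to zero. So the fixed algebra is $W^*(p)$, and the tail algebra of $(x_i)$ is $\C p$.

Group the pairings in the Gaussian moment formula by their connected components. This shows that the free cumulants of $(g_i)$ are the sums of $\delta_\pi$ over connected pairings. By the compression formula \cite[Theorem 14.10]{NS}, the cumulants of order $m$ of $(x_i)$ are those of $(g_i)$ multiplied by $s^{m/2-1}$. Hence $(x_i)$ is the generalized Brownian motion of \cite{BS96} with weights
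$$f(\pi)=s^{|\pi|-c(\pi)},$$
where $|\pi|$ is the number of pairs and $c(\pi)$ the number of components of the crossing graph. In particular, $f(\pi_k)=s^{2k-1}$.

Suppose that $(x_i)$ has the moments of $(X_i(\xi,J\xi))$ for a crossing symmetric twist over $\C$. Selfadjointness gives $\xi=J\xi$. By Lemma \ref{cycle},
$$\operatorname{Tr}\big((s^{-2}D)^k\big)=1/s\qquad(k\ge2).$$
Letting $k\to\infty$, we see that $1/s$ is the multiplicity of the eigenvalue $s^2$ of $D$. This contradicts $1/s\notin\N$.
\end{proof}

\section{Concluding remarks}

The proofs are unchanged if each $x_i$ is a tuple of random variables. The tuple is then represented by several pairs of vectors in one bimodule, with one twist.

Theorem \ref{thm2} is a representation theorem, not a finite list. Every twist over every algebra produces an invariant sequence, and the canonical algebra $\B$ contains a copy of the sequence itself. We do not classify twists, nor decide when two triples give the same distribution. Theorem \ref{thm3}(2) shows that, for tracial models, constants beyond the tail algebra cannot be avoided.

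For a sequence that is only exchangeable, we determine the moments in which each index occurs at most twice, and hence the central limit. We make no claim about its other moments. Faithfulness of $\phi$ is used for the conditional expectations and for the Yang--Baxter equation, so examples with a non-faithful vacuum, such as Boolean ones, are not covered.

\end{document}
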